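\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Os}{O^{*}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lst}{\operatorname{list}}
\newcommand{\Uin}{U_{\mathrm{in}}}
\newcommand{\Uout}{U_{\mathrm{out}}}

\title{Graph Reconstruction from Distance Queries\\ with and without Predictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In graph reconstruction, the edges of a connected $n$-vertex graph are hidden, a query returns the distance between two vertices, and the aim is to find all edges with few queries. For graphs of bounded degree, Mathieu and Zhou gave a randomized algorithm with $\widetilde O(n^{3/2})$ queries in 2013. We improve this bound to $n^{5/4+o(1)}$. We also give a deterministic algorithm with $n^{1+o(1)}\min\{D,\sqrt n\}$ queries, where $D$ is the diameter. Hence the query complexity is almost linear for all bounded-degree graphs of subpolynomial diameter, including all bounded-degree expanders. Both algorithms follow an offline strategy on untrusted predictions and charge every correction to the prediction error. In particular, predicted distances with additive error $\eta$ allow reconstruction with $(1+\eta)n^{1+o(1)}$ queries. To obtain the bounds without predictions, the algorithms compute their own.
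\end{abstract}

\section{Introduction}

For many query problems, checking a solution appears to be much cheaper than finding it, and predictions are a way to connect the two tasks. Erlebach, de~Lima, Megow and Schl\"oter~\cite{EdLMS23} developed this connection for sorting and hypergraph orientation under uncertainty. Their algorithms imitate an offline algorithm on the predicted input. They add queries that the answers have shown to be unavoidable, and they charge the excess cost to prediction errors. Our algorithms for graph reconstruction resemble this scheme, and they improve the worst-case bounds for the problem \emph{without} predictions.

In the \emph{graph reconstruction problem}, we know the vertex set $V$ of a connected, unweighted, undirected graph $G=(V,E)$ with $|V|=n$, and an upper bound $\Delta$ on its maximum degree. A \emph{query} to a pair $u,v\in V$ returns the distance $d(u,v)$ in $G$. The task is to determine $E$ with as few adaptive queries as possible. Some degree bound is needed: it takes $\Omega(n^2)$ queries to tell a star from a star with one additional edge (cf.~\cite{RS07}). In this introduction, $\Delta$ is a constant.

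Mathieu and Zhou~\cite{MZ13} gave a randomized algorithm with $\widetilde O(n^{3/2})$ queries, based on the center selection of Thorup and Zwick~\cite{TZ01}. We are not aware of a better general bound, or of a subquadratic deterministic one. Kannan, Mathieu and Zhou~\cite{KMZ18} showed that $n^{1+o(1)}$ queries suffice to \emph{verify} a given graph, and also to reconstruct it if each query returns an entire shortest path. They asked whether a near-linear number of distance queries suffices for reconstruction. This has been confirmed for outerplanar and chordal graphs~\cite{KMZ18}, graphs without long induced cycles~\cite{BG25}, graphs of bounded treelength~\cite{BG24}, and random regular graphs~\cite{MZ23}. Already for trees, $\Omega(n\log n)$ queries are necessary~\cite{BG25}.

We also consider a model in which the algorithm receives a predicted distance $\overline d(u,v)$ for every pair. It must return the correct graph however wrong the predictions are. As in~\cite{EdLMS23}, we want a small cost for exact predictions (consistency), a bounded cost for arbitrary ones (robustness), and a gradual transition in between. An algorithm of this kind is useful even if nobody supplies predictions, since it can be run on predictions computed with a few queries. Kuszmaul and Narayanan~\cite{KN21} used the algorithm of Lu et al.~\cite{LRSZ21} for generalized sorting in that way.

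\paragraph*{Main results}
Our main result is a randomized algorithm that reconstructs every connected graph of bounded degree with $n^{5/4+o(1)}$ queries in expectation (Theorem~\ref{thm:rand}). It needs no predictions, and its output is always correct.

We first give a deterministic algorithm with $n^{1+o(1)}\min\{1+\eta,\sqrt n\}$ queries, where $\eta$ is the largest error of a predicted distance (Theorem~\ref{thm:det}). Without predictions, it makes $n^{1+o(1)}\min\{D,\sqrt n\}$ queries on graphs of diameter $D$ (Corollary~\ref{cor:diam}). This answers the question of~\cite{KMZ18}, up to a factor of $n^{o(1)}$, for all graphs of diameter $n^{o(1)}$. For arbitrary diameter, it attains the previous randomized exponent $3/2$ deterministically.

All three bounds remain valid for $\Delta=n^{o(1)}$, and all algorithms run in polynomial time. We do not settle the question of~\cite{KMZ18} in full: for graphs of polynomial diameter, the best exponent may lie anywhere between $1$ and $5/4$.

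\section{Preliminaries and error measure}

We assume $n\ge 81$ and $2\le\Delta\le n$, and $\log$ denotes the binary logarithm. Let $N(x)$ be the set of neighbors of $x$, let $B(a,r)=\{v\in V: d(a,v)\le r\}$, and let $\diam(U)=\max_{u,v\in U}d(u,v)$. Distances always refer to $G$. Set
\[
\Lambda=2^{\sqrt{\log n\,\log\Delta}},\qquad
\varepsilon=\sqrt{\frac{\log\Delta}{\log n}},\qquad
\beta=\Lambda^{-5},\qquad
\alpha=\beta\Delta^{-5}.
\]
Then $n^\varepsilon=\Lambda$ and $\Lambda^\varepsilon=\Delta$, and therefore
\begin{equation}\label{eq:par}
\beta^{1+\varepsilon}=\alpha
\qquad\text{and}\qquad
4\Delta^3\alpha\le\beta\le 1-\alpha .
\end{equation}
We write $\Os(f)$ for $O(f\Lambda^c)$ with an absolute constant $c$. Each of $\Delta$, $\log n$ and $1/\alpha$ is $\Os(1)$. If $\Delta=n^{o(1)}$, then $\Lambda=n^{o(1)}$. Our algorithms store all answers and never repeat a query.

\subsection{Preliminaries}

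Adjacent vertices have almost the same distance to any third vertex $a$. A single query to $a$ can therefore exclude many potential neighbors, provided that $a$ is chosen well.

\begin{definition}
A \emph{splitter} of a nonempty set $U\subseteq V$ is a pair of a vertex $a\in V$ and an integer $r\ge0$ with
\[
|U\cap B(a,r)|\ge\alpha|U|
\qquad\text{and}\qquad
|U\cap B(a,r+2)|\le\beta|U|.
\]
It defines the sets $\Uin=U\cap B(a,r+2)$ and $\Uout=U\setminus B(a,r)$, which may overlap.

A \emph{search tree} for $S\subseteq V$ is a binary tree whose nodes are labeled with vertex sets. The root has label $S$. Every inner node $U$ stores a splitter of $U$ and has the children $\Uin$ and $\Uout$.
\end{definition}

The vertex $a$ need not belong to $U$. Given a splitter of a leaf $U$, we \emph{split} the leaf by querying $\{a\}\times U$ and attaching the two children. Such trees, and the size estimate below, come from Indyk's data structure for near neighbors in $\ell_\infty$~\cite{Ind01}.

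\begin{lemma}\label{lem:tree}
In every search tree for $S$, the sizes of all nodes sum to $\Os(|S|)$. If all leaves have size at most $\kappa$, then for any $x\in V$ we can find $N(x)\cap S$ with $\kappa+\Os(1)$ queries.
\end{lemma}

\begin{proof}
By~\eqref{eq:par}, both children of a node $U$ have size at most $(1-\alpha)|U|$, and both are nonempty. So the depth is at most $(\ln n)/\alpha=\Os(1)$. Moreover,
\[
|\Uin|^{1+\varepsilon}+|\Uout|^{1+\varepsilon}
\le(\beta^{1+\varepsilon}+1-\alpha)\,|U|^{1+\varepsilon}=|U|^{1+\varepsilon}.
\]
By induction, the nodes of any one depth have total size at most $|S|^{1+\varepsilon}\le\Lambda|S|$. This proves the first claim.

For the second claim, start at the root. At a node $U$ with splitter $(a,r)$, go to $\Uin$ if $d(a,x)\le r+1$ and to $\Uout$ otherwise. In the first case, all neighbors of $x$ lie in $B(a,r+2)$. In the second case, none lies in $B(a,r)$. Thus, the leaf that we reach contains $N(x)\cap S$, and we query $x$ with all its members.
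\end{proof}

We call this operation a \emph{lookup} of $x$.

Next, we show how to find splitters. For a nonempty multiset $Y$ of vertices, let $\mu_Y(B)$ be the fraction of its members that lie in $B$. We call $Y$ \emph{faithful} for $U$ if its members belong to $U$ and every ball $B$ satisfies
\begin{equation}\label{eq:faith}
\mu_Y(B)\ge2\alpha\ \Rightarrow\ \mu_U(B)\ge\alpha,
\qquad\qquad
\mu_Y(B)<2\alpha\Delta^3\ \Rightarrow\ \mu_U(B)\le\beta .
\end{equation}
By~\eqref{eq:par}, $U$ is faithful for itself. Define
\[
F_Y(a)=\min\{r : \mu_Y(B(a,r))\ge2\alpha\},
\]
and call $a$ \emph{stable} if $\mu_Y\big(B(a,F_Y(a)+2)\big)<2\alpha\Delta^3$. Querying $\{a\}\times Y$ determines $F_Y(a)$ and whether $a$ is stable.

\begin{lemma}\label{lem:descent}
Let $|U|>1/\alpha$, let $Y$ be faithful for $U$, and let $a\in V$. Then $F_Y(a)\ge1$, and the following holds.
\begin{enumerate}
\item[(i)] If $a$ is stable, then $(a,F_Y(a))$ is a splitter of $U$.
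\item[(ii)] Suppose that $a$ is not stable. For each $y\in Y$, let $y^*$ be the vertex reached from $a$ after $\min\{3,d(a,y)\}$ steps on an arbitrary shortest path to $y$. Then $F_Y(y^*)\le F_Y(a)-1$ for some $y\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=F_Y(a)$. Since $\mu_U(B(a,0))\le1/|U|<\alpha$, the first implication in~\eqref{eq:faith} gives $r\ge1$. Statement~(i) is immediate from~\eqref{eq:faith}.

For~(ii), note that all vertices $y^*$ lie in $B(a,3)$, and that
\[
|B(a,3)|\le1+\Delta+\Delta(\Delta-1)+\Delta(\Delta-1)^2\le\Delta^3 .
\]
At least $2\alpha\Delta^3|Y|$ members of $Y$ lie in $B(a,r+2)$. So at least $2\alpha|Y|$ of them have the same vertex $y^*=b$. Each of these satisfies $d(b,y)=\max\{d(a,y)-3,0\}\le r-1$. Hence $F_Y(b)\le r-1$.
\end{proof}

In particular, every minimizer of $F_U$ yields a splitter of $U$. This gives an \emph{offline algorithm}, which knows $G$ and only has to certify it. It starts with the one-node tree for $V$, splits every leaf $U$ of size greater than $1/\alpha$ at a minimizer of $F_U$, and then looks up every vertex. By Lemma~\ref{lem:tree}, it makes $\Os(n)$ queries. This reproves the almost-linear verification bound of~\cite{KMZ18} in the form that we need.

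\subsection{Accuracy of predictions}

We measure the error of predictions $\overline d\colon V\times V\to\mathbb R$ by
\[
\eta=\max_{u,v\in V}|\overline d(u,v)-d(u,v)|.
\]
The predictions need not form a metric, and the algorithm does not know $\eta$. Let $\overline F_U(a)$ be the $\lceil2\alpha|U|\rceil$-th smallest of the values $\overline d(a,u)$ with $u\in U$. The choice that the offline algorithm would make on the predicted input is nearly optimal in the following sense.

\begin{lemma}\label{lem:error}
If $a$ minimizes $\overline F_U$ over $V$, then $F_U(a)\le\min_{b\in V}F_U(b)+2\eta$.
\end{lemma}

\begin{proof}
The function $F_U$ is the same order statistic of the true distances, so it differs from $\overline F_U$ by at most $\eta$. For every $b$, we get $F_U(a)\le\overline F_U(a)+\eta\le\overline F_U(b)+\eta\le F_U(b)+2\eta$.
\end{proof}

\section{Deterministic reconstruction}

In this section, we turn the offline algorithm into an algorithm whose cost grows linearly with $\eta$.

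\begin{theorem}\label{thm:det}
There is a deterministic algorithm that, given predicted distances with error $\eta$, reconstructs $G$ with $\Os(n\cdot\min\{1+\eta,\sqrt n\})$ queries.
\end{theorem}

The predictions $\overline d\equiv0$ have error $D$, which gives the following consequence.

\begin{coro}\label{cor:diam}
Without predictions, a graph of diameter $D$ can be reconstructed deterministically with $\Os(n\cdot\min\{D,\sqrt n\})$ queries.
\end{coro}

\subsubsection*{Overview of the algorithmic ideas}

To split a leaf $U$, we try the vertex that the predictions recommend. If it is not stable, Lemma~\ref{lem:descent} guarantees a better vertex within distance three. Each such correction uses up one of the $2\eta$ units in Lemma~\ref{lem:error}.

The difficulty is that a correction requires the neighbors of vertices that may lie anywhere in the unknown graph. Scanning $V$ costs $n$ queries, whereas we can afford only about $|U|$. The remedy is to always work on a \emph{largest} leaf. Then the unfinished tree itself finds the neighbors of any vertex at the required price.

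\subsubsection*{Precise algorithm and formal analysis}

\begin{algorithm}[ht]
\KwIn{Vertex set $V$, degree bound $\Delta$, predictions $\overline d$}
$T\gets$ the search tree with the single node $V$\;
\While{$T$ has a leaf of size greater than $1/\alpha$}{
 $U\gets$ a largest leaf of $T$\;
 $a\gets$ a minimizer of $\overline F_U$; query $\{a\}\times U$\;
 \While{$a$ is not stable for $Y=U$}{
  find $B(a,3)$ by breadth-first search, using lookups in $T$\;
  query $B(a,3)\times U$\;
  $a\gets$ a minimizer of $F_U$ in $B(a,3)$\;
 }
 split $U$ with $(a,F_U(a))$\;
}
look up every vertex in $T$ and return the edges found\;
\caption{Reconstruction with predicted distances}
\label{alg:det}
\end{algorithm}

\begin{lemma}\label{lem:det}
Algorithm~\ref{alg:det} reconstructs $G$ with $\Os((1+\eta)n)$ queries.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:descent}(i), $T$ is a search tree for $V$ at all times. So every lookup returns a complete neighborhood, and the output is correct.

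Consider the iteration for a leaf $U$. By Lemma~\ref{lem:descent}(ii), each pass through the inner loop lowers $F_U(a)$ by at least one. By Lemma~\ref{lem:error}, there are at most $2\eta$ passes. A pass makes at most $\Delta^3$ lookups and $\Delta^3|U|$ further queries. As $U$ is a largest leaf, each lookup costs $|U|+\Os(1)$ queries. Hence the iteration costs $\Os((1+\eta)|U|)$.

By Lemma~\ref{lem:tree}, these costs sum to $\Os((1+\eta)n)$. Each of the $n$ final lookups costs $\Os(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We first compute predictions with error at most $R=\lceil\sqrt n\rceil$. While some vertex has distance greater than $R$ from all centers chosen so far, we make it a center and query it with all vertices. The balls of radius $\lfloor R/2\rfloor$ around the centers are disjoint. Each has at least $R/2$ vertices because $G$ is connected. So there are at most $2n/R$ centers, and we spend $O(n^{3/2})$ queries.

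Let $z(u)$ be a center closest to $u$. The predictions $\overline d(u,v)=d(z(u),v)$ have error at most $R$, so Algorithm~\ref{alg:det} makes $\Os(n^{3/2})$ queries on them. We alternate, query by query, between this procedure and Algorithm~\ref{alg:det} on the given predictions, and we stop when either one finishes.
\end{proof}

\section{Randomized reconstruction}

We now prove the main result. In this section, $R=\lceil n^{1/4}\rceil$.

\begin{theorem}\label{thm:rand}
There is a randomized algorithm that always reconstructs $G$ and makes $\Os(n^{5/4})$ queries, both in expectation and with probability at least $1-n^{-2}$.
\end{theorem}

\subsection{An algorithm that learns its predictions}

\subsubsection*{Overview of the algorithmic ideas}

If we replace $U$ by a small random sample, the cost of a correction lies almost entirely in following shortest paths. A \emph{step request} $(x,y)$, with $x\ne y$, asks for a neighbor $x'$ of $x$ with $d(x',y)=d(x,y)-1$. Our aim is to answer such requests cheaply.

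We first refine a search tree for $V$ until its leaves have size about $\sqrt n$. This tree answers any request with $\Os(\sqrt n)$ queries and serves as the robust fallback. In addition, we maintain a family of vertex sets of diameter $\Os(R)$, and we predict that every edge lies inside one of them. Since their diameter is small, we can afford to refine search trees for these sets completely.

A request always has a valid answer. If the predicted sets contain none, then the prediction is certainly wrong at $x$. Only then do we use the fallback, in the spirit of the mandatory queries of~\cite{EdLMS23}. It reveals a mispredicted edge, which we use to update the sets. We show that this happens only $\Os(n/R)$ times.

\subsubsection*{Precise algorithm and formal analysis}

The algorithm performs random \emph{experiments}, each with fresh randomness and each depending on a constant $K$. Conditioned on the past, an experiment fails with probability $n^{-\Omega(K)}$. Whenever the algorithm splits a set, it learns the sizes of the parts and checks the required bounds. If a check fails, or a subroutine cannot continue, it gives up and queries all pairs.

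The procedure $\textsc{Search}(U,t)$, for $|U|>1/\alpha$ and an integer $t\ge0$, is one experiment. It is local search from the best of many random starting points, a method due to Aldous~\cite{Ald83}.
\begin{enumerate}
\item Draw a multiset $Y$ of $\lceil K\ln n/\alpha\rceil$ independent uniform members of $U$.
\item Evaluate $F_Y$ on one member of $U$ and on $t$ independent uniform vertices of $V$. Let $a$ be one of these vertices with the smallest value.
\item While $a$ is not stable, make a \emph{move}: find the vertices $y^*$ of Lemma~\ref{lem:descent}(ii) with at most $3|Y|$ step requests, evaluate $F_Y$ on them, and replace $a$ by one with a small value $F_Y(y^*)<F_Y(a)$.
\item Return $(a,F_Y(a))$.
\end{enumerate}

\begin{lemma}\label{lem:search}
With probability $1-n^{-\Omega(K)}$, the following holds whichever valid answers the requests receive. $\textsc{Search}(U,t)$ returns a splitter of $U$ after $\ell\le\diam(U)$ moves, and $\ell\le Kn\ln n/t$ if $t\ge1$. It makes $\Os(\ell)$ step requests and $\Os(1+t+\ell)$ queries of its own.
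\end{lemma}

\begin{proof}
Let $B$ be a ball. If $\mu_U(B)<\alpha$, a Chernoff bound gives $\Pr[\mu_Y(B)\ge2\alpha]\le e^{-\alpha|Y|/3}$. If $\mu_U(B)>\beta$, it gives $\Pr[\mu_Y(B)<\beta/2]\le e^{-\beta|Y|/8}$. There are at most $n^2$ balls, and $2\alpha\Delta^3\le\beta/2$. So $Y$ is faithful with probability at least $1-n^{2-K/3}$. In that case, Lemma~\ref{lem:descent} shows that every move is possible and that the result is a splitter.

Every move lowers $F_Y$, and $F_Y(u)\le\diam(U)$ for $u\in U$. Hence $\ell\le\diam(U)$.

Now let $t\ge1$ and $M=\lceil Kn\ln n/t\rceil$. Since $\ell<n$, we may assume $M\le n$. Fix $Y$ and sort $V$ by nondecreasing $F_Y$. The $t$ random vertices miss the first $M$ positions with probability at most $(1-M/n)^t\le n^{-K}$. Otherwise, fewer than $M$ vertices have a smaller value than the starting vertex, so $\ell\le M-1$.

The cost bounds follow from $|Y|=\Os(1)$.
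\end{proof}

The main ingredient is the following lemma, which we prove in Sections~\ref{sec:cover} and~\ref{sec:steps}.

\begin{lemma}\label{lem:steps}
Suppose that we have a search tree $T$ for $V$ whose leaves have size at most $\max\{\sqrt n,1/\alpha\}$. There is a procedure that performs $\Os(n)$ experiments and, if none fails, answers any adaptively chosen sequence of $q$ step requests with $\Os(q+Rn)$ queries in total. Leaves of $T$ may be split between requests.
\end{lemma}

\begin{algorithm}[ht]
\KwIn{Vertex set $V$, degree bound $\Delta$}
$T\gets$ the search tree with the single node $V$\;
\While{$T$ has a leaf of size greater than $\max\{\sqrt n,1/\alpha\}$}{
 $U\gets$ a largest leaf of $T$\;
 split $U$ with $\textsc{Search}(U,R|U|)$, answering requests by lookups in $T$\;
}
\While{$T$ has a leaf $U$ of size greater than $\max\{R,1/\alpha\}$}{
 split $U$ with $\textsc{Search}(U,R|U|)$, answering requests by Lemma~\ref{lem:steps}\;
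}
look up every vertex in $T$ and return the edges found\;
\caption{Randomized reconstruction without given predictions}
\label{alg:rand}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Consider Algorithm~\ref{alg:rand}. All splitters are checked, so the output is correct by Lemma~\ref{lem:tree}. Assume for now that no experiment fails. By Lemma~\ref{lem:search}, the search for a node $U$ of $T$ makes $\Os(n/(R|U|))$ moves.

In the first loop, $|U|>\sqrt n$, so there are $\Os(\sqrt n/R)=\Os(R)$ moves. To answer a request $(x,y)$, we look up $x$ and query $y$ with $x$ and its neighbors. As $U$ is a largest leaf, this costs $\Os(|U|)$. The node $U$ therefore costs $\Os(R|U|)$.

In the second loop, $|U|>R$. Since $n\le R^4$, we have $n/(R|U|)\le R|U|$. So the node $U$ accounts for $\Os(R|U|)$ requests and $\Os(R|U|)$ other queries.

By Lemma~\ref{lem:tree}, these bounds sum to $\Os(Rn)$ over all nodes of $T$. By Lemma~\ref{lem:steps}, the requests of the second loop cost $\Os(Rn)$ queries altogether. So do the final lookups. The total is $\Os(Rn)=\Os(n^{5/4})$.

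The number of experiments is $\Os(n)=n^{O(1)}$, with an exponent that does not depend on $K$. For sufficiently large $K$, the probability that any of them fails is at most $n^{-2}$. No run makes more than $n^2$ queries, so the bound also holds in expectation.
\end{proof}

\subsection{Maintaining the predicted sets}\label{sec:cover}

The initial prediction is a partition of $V$ into small connected sets.

\begin{lemma}\label{lem:pieces}
There is a procedure with at most $n$ experiments that, if none fails, uses $\Os(n)$ queries to partition $V$ into at most $12\Delta n/R$ \emph{pieces}, each of diameter less than $R$.
\end{lemma}

\begin{proof}
Call a set $S$ \emph{rooted} at $s\in S$ if it contains every shortest path from $s$ to each of its members. Such a set is connected, and $V$ is rooted at any vertex. For $z\in S$, let
\[
S_z=\{v\in S: d(s,v)=d(s,z)+d(z,v)\}.
\]
The set $S_z$ is rooted at $z$, because a shortest path from $z$ to $v\in S_z$ is the end of a shortest path from $s$ to $v$. For $z\ne s$, the set $S\setminus S_z$ is rooted at $s$: if a shortest path from $s$ to $v\in S$ meets $S_z$, then $v\in S_z$.

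Let $|S|>R\ge3$. Among the vertices $w\in S$ with $|S_w|>|S|/2$, which include $s$, choose one farthest from $s$. The set $S_w\setminus\{w\}$ is covered by the sets $S_z$ of the neighbors $z\in S$ of $w$ with $d(s,z)=d(s,w)+1$. One of these sets therefore satisfies
\[
\frac{|S|}{2}\ \ge\ |S_z|\ \ge\ \frac{|S|/2-1}{\Delta}\ \ge\ \frac{|S|}{4\Delta}.
\]
We query all of $S$ with $s$ and with $\lceil K\Delta\ln n\rceil$ independent uniform members of $S$. The answers give an estimate of $|S_z|/|S|$ for every $z\in S$. By Chernoff bounds, with probability $1-n^{-\Omega(K)}$ some estimate lies in $[\frac1{6\Delta},\frac23]$, and for every such estimate the true value lies in $[\frac1{12\Delta},\frac34]$.

We take such a $z$ and recurse on $S_z$ and $S\setminus S_z$, stopping at sets of size at most $R$. The recursion has depth $O(\Delta\log n)$, and each of its levels costs $\Os(n)$ queries. Every final set is connected and has between $R/(12\Delta)$ and $R$ vertices.
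\end{proof}

A family $\mathcal Z$ of vertex sets \emph{covers} an edge if one of its sets contains both endpoints. The next lemma bounds the number of prediction errors. Its construction is an online clustering in the tradition of sparse covers~\cite{AP90} and streaming spanners~\cite{FKMSZ08}.

\begin{lemma}\label{lem:cover}
Given the pieces, we can maintain a family $\mathcal Z$, without queries, under \emph{reports} of edges of $G$ that are currently not covered. Sets may be added and may grow, but they never shrink or disappear. For every sequence of reports:
\begin{enumerate}
\item[(i)] every vertex belongs to $\Os(1)$ sets;
\item[(ii)] every set has diameter $\Os(R)$;
\item[(iii)] the sequence has length $\Os(n/R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil\Lambda\rceil$. We maintain a forest of \emph{groups}. The groups of level $0$ are the pieces. A group of level $i+1$ is the union of its children, which have level $i$, and it may gain children over time. The groups of any one level are thus disjoint.

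Each group $C$ has an initially empty set $\lst(C)$ of at most $k$ other groups of its level, each joined to $C$ by an edge of $G$. We call $C$ \emph{full} if $|\lst(C)|=k$. Exactly the full groups have a parent. A group may also be \emph{marked} by one group of the next level. For every group $C$, the family $\mathcal Z$ contains the set
\[
Z(C)=C\cup\bigcup\{C' : C\in\lst(C')\}.
\]

When an edge $xx'$ is reported, let $C$ and $C'$ be the pieces containing $x$ and $x'$. As long as both are full, replace both by their parents. By symmetry, assume that the resulting $C$ is not full. Since $xx'$ is not covered, we have $C'\ne C$ and $C'\notin\lst(C)$. Add $C'$ to $\lst(C)$. If $C$ becomes full, give it a parent as follows.
\begin{itemize}
\item If some member of $\lst(C)$ is marked by a group $P$, make $C$ a child of $P$.
\item Otherwise, create a group $P$ with the single child $C$, its \emph{founder}, and mark all members of $\lst(C)$ by $P$.
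\end{itemize}

Each group of level $i+1$ marks $k$ groups of level $i$, and no group is marked twice. If there are $p$ pieces, level $i$ therefore has at most $p/k^i$ groups. So there are at most $2p$ groups, and every level $i$ that occurs satisfies $i\le\log n/\log k\le\sqrt{\log n}$.

Each report adds an entry to a list, so there are at most $2pk=\Os(n/R)$ reports. This is~(iii).

On a given level, a vertex of the group $C$ belongs only to $Z(C)$ and to the sets $Z(C')$ with $C'\in\lst(C)$. These are at most $k+1$ sets, which gives~(i).

For~(ii), we show by induction that a group of level $i$ has diameter at most $5^iR-1$. This holds for pieces. The list of any child of a group $P$ shares a member with the list of the founder of $P$. So any two children of $P$ are the ends of a sequence of at most five groups of level $i$ in which consecutive groups are joined by an edge. Thus, $\diam(P)\le5(5^iR-1)+4=5^{i+1}R-1$. In the same way, $\diam(Z(C))\le3\cdot5^iR$ for $C$ of level $i$. Finally, $5^{\sqrt{\log n}}\le\Lambda^3$.
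\end{proof}

\subsection{Answering step requests}\label{sec:steps}

It remains to maintain search trees for the growing sets of $\mathcal Z$. Building these trees produces further step requests, which may in turn change $\mathcal Z$. As in Algorithm~\ref{alg:det}, we resolve this circularity by giving priority to a largest leaf.

\begin{proof}[Proof of Lemma~\ref{lem:steps}]
Compute the pieces and initialize $\mathcal Z$. Following Bentley and Saxe~\cite{BS80}, we represent each set $Z\in\mathcal Z$ by static \emph{blocks}. We order its vertices by their time of arrival. We cut this sequence into consecutive blocks whose sizes are the powers of two in the binary expansion of $|Z|$, largest first. Blocks of different sets are treated as different.

Over the whole run, a vertex of $Z$ belongs to at most one block of $Z$ of each size, and a block that has been replaced never returns. By Lemma~\ref{lem:cover}(i), all blocks ever created have total size $\Os(n)$.

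Each block has its own search tree, initially a single node. When a block is replaced, we discard its tree and any unfinished searches in it. By Lemma~\ref{lem:tree},
\begin{equation}\label{eq:total}
\sum_U|U|=\Os(n),
\end{equation}
where $U$ ranges over all nodes ever created in the trees of blocks.

\medskip\noindent\textbf{Serving one request.}
We \emph{serve} a request $(x,y)$ as follows.
\begin{enumerate}
\item Look up $x$ in the trees of all current blocks of all sets $Z\in\mathcal Z$ that contain $x$. If one of the neighbors found is closer to $y$ than $x$ is, return it.
\item Otherwise, look up $x$ in $T$ and choose a neighbor $x'$ that is closer to $y$. Report the edge $xx'$, update the blocks, and return $x'$.
\end{enumerate}
Step~1 finds every covered edge at $x$, so the edge reported in Step~2 is indeed not covered. By Lemma~\ref{lem:cover}(iii), all executions of Step~2 together cost
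\[
\Os\big((n/R)\cdot\sqrt n\big)=\Os(Rn)
\]
queries. Step~1 makes $\Os(1)$ lookups by Lemma~\ref{lem:cover}(i). It therefore costs $\Os(\kappa)$ queries, where $\kappa$ is the largest size of a leaf among all current block trees.

\medskip\noindent\textbf{Refining the block trees.}
Before serving each of the $q$ given requests, we repeat the following while $\kappa>1/\alpha$. Choose a leaf $U$ of size $\kappa$ in a current block tree. Start $\textsc{Search}(U,0)$, or resume it if it has been started before, and let it run until it makes a request or returns. In the first case, serve that one request and suspend the search. In the second case, split $U$.

Each node is searched at most once. By~\eqref{eq:total}, there are thus $\Os(n)$ experiments. A node $U$ is contained in a set of $\mathcal Z$, so $\diam(U)=\Os(R)$ by Lemma~\ref{lem:cover}(ii). By Lemma~\ref{lem:search}, its search makes $\Os(R)$ requests and $\Os(R)$ queries of its own. In particular, the refinement terminates.

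Every request of the search for $U$ is served at a moment when $\kappa=|U|$. Apart from Step~2, the node $U$ therefore costs $\Os(R|U|)$ queries, even if its search is discarded before it ends. By~\eqref{eq:total}, all refinements together cost $\Os(Rn)$.

Finally, each of the $q$ given requests is served when $\kappa\le1/\alpha$, so it costs $\Os(1)$ queries apart from Step~2. The total is $\Os(q+Rn)$.
\end{proof}

\section{Final remarks}

Following a verification strategy on inaccurate predictions reduces the exponent for reconstructing bounded-degree graphs from $3/2$ to $5/4$, and to $1$ if the diameter is subpolynomial. The remaining cost comes from long walks to a splitter. By Theorem~\ref{thm:det}, an almost-linear algorithm for all bounded-degree graphs exists if and only if all distances can be estimated within an additive error of $n^{o(1)}$ using $n^{1+o(1)}$ queries. It is also open whether the factor $\Lambda^{O(1)}$ can be made polylogarithmic, even for exact predictions.

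\end{document}
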